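# Generic minimality of strong foliations and density of stable ergodicity under domination

Claude

*Autonomous unpublished manuscript*

**Abstract.** Núñez and Rodriguez Hertz proved that, for a $C^1$-generic volume-preserving diffeomorphism, a minimal expanding foliation is stably minimal if some periodic point has the matching index. We show that the minimality hypothesis is automatic: every strong unstable foliation of a generic volume-preserving diffeomorphism is minimal. We also prove that stable ergodicity, and in fact the stable Bernoulli property, is $C^1$-dense among all volume-preserving diffeomorphisms with a dominated splitting.

## 1. Results

Let $M$ be a closed connected manifold of dimension $d\ge2$ with a smooth probability volume $m$. Let $\mathcal D\subset\mathrm{Diff}^1_m(M)$ be the open set of maps with a nontrivial dominated splitting $TM=E\oplus E'$, where $E$ dominates $E'$.

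If $E$ is uniformly expanded, it is tangent to an invariant *strong unstable foliation* $W$. These are the expanding foliations of [NR1, §3]. Nothing more is assumed about $E'$. The foliation is *minimal* if all its leaves are dense. It is *stably minimal* if its continuation is minimal for every $C^2$ map in a $C^1$-neighborhood in $\mathrm{Diff}^1_m(M)$.

### Previous results

Núñez and Rodriguez Hertz [NR1, Theorems A and B] proved the following for generic $f\in\mathrm{Diff}^1_m(M)$. *If $W$ is minimal and some hyperbolic periodic point has unstable index $\dim W$, then $W$ is stably minimal, and nearby conservative $C^2$ maps have an essentially dense hyperbolic ergodic component.*

The best unconditional minimality results concern partially hyperbolic maps, with $TM=E^u\oplus E^c\oplus E^s$ and both $E^u,E^s$ nontrivial, and require $\dim E^c=1$. In that conservative class, Crovisier and Potrie [CP], using work of Avila, Crovisier and Wilkinson [ACW3] and improving [BDU], proved that both strong foliations are generically minimal. On an open dense subset they obtain robust topological mixing and, outside the Anosov case, robust minimality.

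Stable ergodicity is $C^1$-dense among conservative partially hyperbolic maps [ACW2]. Beyond partial hyperbolicity it was known under additional hypotheses, such as chain-hyperbolicity [Ob] or, in dimension three, a minimal expanding foliation [NR2]; see also [NOR].

### New results

**Theorem A.** *For generic $f\in\mathrm{Diff}^1_m(M)$, every strong unstable foliation $W$ of $f$ is minimal. If some hyperbolic periodic point has unstable index $\dim W$, then $W$ is stably minimal.*

**Theorem B.** *There is an open and dense subset of $\mathcal D$ in which every $C^{1+\alpha}$ diffeomorphism, $\alpha>0$, is Bernoulli and has nonzero Lyapunov exponents with respect to $m$.*

**Theorem C.** *Among partially hyperbolic maps in $\mathrm{Diff}^1_m(M)$, with any center dimension, an open and dense subset consists of maps that are robustly topologically mixing in $\mathrm{Diff}^1(M)$.*

Theorem A turns the main hypothesis of [NR1, Theorem A] into a conclusion. We do not remove the periodic point from the stability assertion. Theorem B replaces all hypotheses of [NR1, Theorem B] by domination, and replaces its essentially dense component by one of full measure.

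Generically, a nonzero Lyapunov exponent on a set of positive volume implies a dominated splitting [ACW1]. In dimension three, one bundle of such a splitting is one-dimensional, hence uniformly hyperbolic. Theorems A and B therefore prove all three conjectures in the introduction of [NR1]. In particular, **generically, positive metric entropy implies stable ergodicity**. With the density of smooth conservative maps [Av], Theorem B also gives the density of stable ergodicity conjectured in [ACW2, §2.5].

### Method

We first perturb at all scales down to $\eta$, so that the resulting map with independent noise of scale $\eta$ mixes in time $\eta^{-o(1)}$. We then show that a single fixed realization of the noise imitates this Markov chain on every unstable disc.

Random $C^1$ perturbations were used in [Bo, ACW1, ACW2]. The iteration over scales is in the spirit of [AV], and our comparison of quadratic forms is inspired by spectral sparsification [SS]. The last section uses hyperbolic times [ABV], the ergodicity criterion of [HHTU], and the "SH" idea of [PS].

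For $d=2$ the maps in $\mathcal D$ are Anosov and the theorems are classical. We assume $d\ge3$ from now on. We write $|x-y|$ for distance in $M$ and $\|u\|$ for the norm in complex $L^2(m)$. The subspace of mean-zero functions is $L^2_0$.

## 2. Unstable discs and the perturbation theorem

Fix $f_0\in\mathcal D$, a dominated splitting $E\oplus E'$, and a metric in which domination holds in one iterate [Go]. Fix $N\ge1$ and $a>0$, and put
$$\varphi(x)=\tfrac1N\log\|Df_0^{-N}|_{E(x)}\|.$$
Let $\mathcal U$ be a small open neighborhood of $f_0$ in $\mathrm{Diff}^1(M)$, and let $\mathcal U_m=\mathcal U\cap\mathrm{Diff}^1_m(M)$. Let $\Lambda\ge2$ be a Lipschitz constant for all $g^{\pm1}$ with $g\in\mathcal U$.

A point $x$ is *$n$-hyperbolic* for $g$, where $1\le n\le\infty$, if
$$\sum_{i=0}^{k-1}\varphi(g^{-i}x)\le-ak\qquad\text{for all integers }1\le k\le n.$$

We recall the standard graph transform construction [HPS, §5]. There are diffeomorphisms $\hat g_x:T_xM\to T_{gx}M$ equal to $\exp_{gx}^{-1}\circ g\circ\exp_x$ on a ball of uniform radius $r_1$. The Lipschitz constant of $\hat g_x-D_xg$ is as small as we wish if $r_1$ and $\mathcal U$ are small.

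A *graph at $x$* is the graph $\Gamma$ of a $1$-Lipschitz map $\gamma:E_g(x)\to E'_g(x)$ with $\gamma(0)=0$. We call
$$\Gamma[\rho]=\exp_x\{v+\gamma(v):|v|<\rho\}$$
a *disc of radius $\rho$ centered at $x$*. There are constants $\theta<1$, $C_0$, $c_0$ and $\rho_0$, with $C_0\rho_0$ much smaller than $r_1$, such that the following hold.

**(D1)** The maps $\hat g_x$ send graphs to graphs and contract the distance $\sup_{v\neq0}|\gamma_1(v)-\gamma_2(v)|/|v|$ by the factor $\theta$. The unique invariant family $\Gamma_g(x)$ consists of $C^1$, $\frac12$-Lipschitz graphs and is continuous in $(g,x)$. We put $W^g_\rho(x)=\Gamma_g(x)[\rho]$.

**(D2)** Suppose $x$ is $n$-hyperbolic, $n<\infty$, and $\Gamma$ is the image at $x$ of a graph $\Gamma'$ at $g^{-n}x$. Then $g^{-k}$ is $C_0e^{-ak/2}$-Lipschitz on $\Gamma[\rho_0]$ for $k\le n$, and $g^{-n}(\Gamma[\rho_0])\subset\Gamma'[C_0e^{-an/2}\rho_0]$.

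**(D3)** $W^g_{\rho_0}(x)$ contains a disc of radius $c_0\rho_0$ centered at each point of $W^g_{\rho_0/2}(x)$.

For (D2), note that $N$ backward steps from a graph at $y$, read in $E_g$-coordinates, have Lipschitz constant at most $e^{N(\varphi(y)+a/2)}$. Multiply these bounds and average their logarithms over the $N$ possible offsets of the blocks. Property (D3) follows by changing exponential charts, using the slope bound $\frac12$.

Let $\mathcal V$ be a weak-$*$ open neighborhood of $m$ and $O\subset M$ a nonempty open set. A sequence $(x_1,\dots,x_L)$ is *$(\mathcal V,O)$-typical* if $\frac1L\sum_t\delta_{x_t}\in\mathcal V$ and $x_L\in O$.

**Theorem 2.1.** *Fix $\mathcal V$, $O$, $L_0\geq 1$ and $0<\rho\le\rho_0/2$. Let $\mathcal G$ be the set of $g\in\mathcal U$ for which there is $L\ge L_0$ with the following property: for every $\infty$-hyperbolic point $x$, some $y\in W^g_\rho(x)$ has $(gy,\dots,g^Ly)$ $(\mathcal V,O)$-typical. Then $\mathcal G$ is open, and $\mathcal G\cap\mathcal U_m$ is dense in $\mathcal U_m$.*

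Openness follows from compactness of $M$: being $\infty$-hyperbolic is a closed condition on $(g,x)$, the discs vary continuously, and typicality is an open condition. Sections 3–5 prove density. We need one more geometric fact.

**Lemma 2.2.** *There are $a_0,r_0,C>0$ such that, if $\Phi$ is a composition of $t$ maps in $\mathcal U$ and $\Lambda^tr\le r_0$, then*
$$m\big(B(x,r)\cap\Phi^{-1}B(y,r)\big)\le Ce^{-a_0t}r^d\qquad\text{for all }x,y.$$

*Proof.* Let $k=\dim E$. The product of the Jacobians of $Df_0^t$ on $E$ and $E'$ is bounded above and below. Domination therefore forces the Jacobian on $E$ to grow exponentially, uniformly on $M$.

Take a narrow cone field around $E$. For small $\mathcal U$ and $r_0$, maps in $\mathcal U$ preserve it, both for tangent vectors and for secants $\exp_p^{-1}p'$ with $|p-p'|\le2r_0$. Moreover, $\Phi$ multiplies the volume of $k$-planes in the cone by at least $ce^{a_0t}$.

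In the chart $\exp_x$, foliate $B(x,r)$ by flat discs $D$ parallel to $E(x)$. All secants of $\Phi(D)$ lie in the cone. Hence $\Phi(D)\cap B(y,r)$ is a Lipschitz graph over a subset of a $k$-ball of radius $Cr$, and has volume at most $Cr^k$. Thus $D\cap\Phi^{-1}B(y,r)$ has volume at most $Ce^{-a_0t}r^k$. Integrate over $D$. ∎

## 3. Random perturbations

Fix $f\in\mathcal U_m$. Let $K$ be a large integer and set
$$J=K^5,\qquad \varepsilon=J^{-2},\qquad \ell_j=2^{-j},\qquad \eta=\ell_J.$$
All asymptotic notation refers to $K\to\infty$. Positive constants $C,c$ do not depend on $K$ or $j$. We use $j_0\le j\le J$, where $j_0$ is a large fixed constant.

### Layers

Let $\ell=\ell_j$ and $\sigma=\varepsilon\ell$. Fix a finite atlas in which $m$ is Lebesgue measure, and a maximal $\ell$-separated set $\mathcal N_\ell\subset M$. Attach to the points $z\in\mathcal N_\ell$ independent parameters $\xi_z$, uniform in the unit ball of $\mathbb R^d$.

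In a chart around $z$, take a divergence-free vector field, linear in $\xi_z$, that equals $\xi_z$ on $B(z,3\ell)$ and is supported in $B(z,4\ell)$. We may take its size at most $C|\xi_z|$ and its derivative at most $C/\ell$. To construct it, cut off a linear primitive of the constant $(d-1)$-form corresponding to $\xi_z$. Let $h_z$ be its time-$\sigma$ map.

Split $\mathcal N_\ell$ into a bounded number of classes, with disjoint supports within each class, and compose the $h_z$ class by class. We call the resulting random map $h$ a *layer of scale $\ell$*. It preserves $m$, moves points by at most $C\sigma$, and is $C\varepsilon$-close to the identity in $C^1$.

We consider random maps
$$G=F_2\circ h\circ F_1,\qquad F=F_2\circ F_1.\tag{3.1}$$
Here $F_1,F_2$ are deterministic and preserve $m$, the map $F_1$ moves points by at most $C\sigma$, and $F_2$ and all realizations of $G$ lie in $\mathcal U$. Such maps have two properties.

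**(N1)** $G(x)$ depends only on the $\xi_z$ with $|z-x|<5\ell$, and $|Gx-Fx|\le C\sigma\le\ell$.

**(N2)** If $|z-x|\le\ell$, then, conditionally on all parameters except $\xi_z$, the point $G(x)$ has density at most $C\sigma^{-d}$. Its unconditional density $p(x,\cdot)$ is at least $c\sigma^{-d}$ on $B(Fx,c\sigma)$.

Property (N1) holds because $F_1$ and all partial compositions of $h$ move points by $O(\sigma)$. For (N2), write $h=h''h_zh'$. Near $h'F_1x$, the map $h_z$ is translation by $\sigma\xi_z$, and $F_2h''$ preserves $m$. This gives the upper bound. With probability at least $c$, the boundedly many other parameters near $z$ are all so small that $h'$ and $h''$ move points there by a small fraction of $\sigma$. This gives the lower bound.

### The Markov chain

Let $(X_t)$ be the chain obtained by applying independent copies of $G$. Denote its operator by $Pu=\mathbb E(u\circ G)$ and its $t$-step density by $p_t(x,y)$. The chain preserves $m$, and its time reversal has density $p_t(y,x)$. The norm $\|p_t\|_\infty$ is nonincreasing in $t$, and
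$$\|p_t\|_\infty\le C\sigma^{-d}e^{-a_0t}\qquad\text{if }\Lambda^t\ell\le r_0.\tag{3.2}$$
Indeed, $p_t(x,y)\le C\sigma^{-d}\,\mathbb P_x(X_{t-1}\in B(F^{-1}y,C\sigma))$. Condition on all the random maps except the first, and apply (N1), (N2) and Lemma 2.2.

By (N1), $|X_{i+k}-F^kX_i|\le\Lambda^k\ell$. Define
$$Z_n(F,\ell)=\{x:|F^kx-x|\le11\Lambda^n\ell\text{ for some }1\le k\le n\}.$$
The triangle inequality gives
$$|X_{i+k}-X_i|\le10\ell,\quad1\le k\le n\quad\Longrightarrow\quad X_{i+k}\in Z_n(F,\ell).\tag{3.3}$$

We will repeatedly use the following *exploration principle*. Compute an orbit of a single random map $G$ by revealing, at each step, the parameters within $5\ell$ of the current point. Unrevealed parameters remain independent and uniform. Consequently, the orbit has the law of the chain until it needs a parameter that was already revealed.

### A modulus of continuity

Let $\lambda_i$ be the eigenvalues of the Laplacian associated with $\int|\nabla u|^2dm$, and let $u_i$ be the coefficients of $u$ in an orthonormal eigenbasis. Define the Hilbert seminorm $\omega_r$ by
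$$\omega_r(u)^2=\inf_{w\in C^1}\big(\|u-w\|^2+r^2\|\nabla w\|^2\big)=\sum_i\frac{r^2\lambda_i}{1+r^2\lambda_i}|u_i|^2.$$
Then $\omega_r(u)\le\|u\|$, and $\omega_r\le\omega_{Ar}\le A\omega_r$ for $A\ge1$. Since $M$ is connected, $\|u\|\le Cr^{-1}\omega_r(u)$ for $u\in L^2_0$ and $r\le1$.

Given a complex number $\zeta$ of modulus one, put $S=\bar\zeta P$. With $X_0$ distributed by $m$, define
$$\mathcal E_t(u)=\mathbb E|u(X_t)-\zeta^tu(X_0)|^2=2\operatorname{Re}\langle u-S^tu,u\rangle.$$
Jensen's inequality gives $\|S^tu-u\|^2\le\mathcal E_t(u)$. We also have, for every realization of $G$,
$$\|u\circ G-u\circ F\|\le C\omega_\sigma(u),\qquad \omega_\sigma(u)^2\le C\mathcal E_1(u).\tag{3.4}$$

For the first inequality, the left side is at most $2\|u\|$. It is also at most $C\sigma\|\nabla u\|$, by integration along the volume-preserving flows defining $h$. Now use the definition of $\omega_\sigma$.

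For the second, $\mathcal E_1(u)$ is at least the mean conditional variance of $u(X_1)$ given $X_0$. By (N2), this is at least
$$c\sigma^{-d}\iint_{|y-y'|\le c\sigma}|u(y)-u(y')|^2\,dm\,dm.$$
This expression bounds $c\,\omega_\sigma(u)^2$, as one sees by taking for $w$ a mollification of $u$ at scale $c\sigma$.

## 4. A perturbation whose noisy version mixes quickly

Put $t_1=\lceil J^{9/10}\rceil$.

**Proposition 4.1.** *There are maps $g\in\mathcal U_m$, converging to $f$ in $C^1$ as $K\to\infty$, such that*
$$m(Z_{t_1}(g,\eta))\le\eta^de^{o(J)}\tag{4.1}$$
*and the following holds. Let $P$ be the operator of $G=g\circ h$, where $h$ is a layer of scale $\eta$. There is an integer $\tau\le e^{O(K^4\log K)}$ such that, for all bounded measurable $\psi$ and all $t\ge\tau$,*
$$\sup_x\Big|P^t\psi(x)-\int\psi\,dm\Big|\le J^{-1}\|\psi\|_\infty.\tag{4.2}$$

We will find $g$ among the realizations of
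$$g=f\circ h^{(j_0)}\circ\cdots\circ h^{(J)},\tag{4.3}$$
where the $h^{(j)}$ are independent layers of scale $\ell_j$. Since $J\varepsilon\to0$, all realizations converge to $f$. Conditionally on the layers other than the $j$th, $g$ has the form (3.1). Denote the corresponding map $F$ by $F^{(j)}$.

**Lemma 4.2 (short returns).** *For $x\in M$, $1\le n\le J$ and $r\ge\eta$, the random map (4.3) satisfies*
$$\mathbb P\big(|g^kx-x|\le r\text{ for some }1\le k\le n\big)\le J^{Cn}r^d.$$

*Proof.* Let $x_k=g^kx$ and $\delta_0=1$. For $k\geq1$, let $\delta_k$ be $\min_{i<k}|x_k-x_i|$, truncated to the interval $[\eta,1]$. Explore the orbit in all layers at once, and let $\mathcal F_k$ be the information revealed in computing $x_1,\dots,x_k$.

If $\delta_k>6\eta$, choose $j$ with $c\delta_k\le6\ell_j<\delta_k$, and $z\in\mathcal N_{\ell_j}$ within $\ell_j$ of $x_k$. The parameter of layer $j$ at $z$ is unrevealed. By (N2), $x_{k+1}$ has conditional density at most $C(\varepsilon\delta_k)^{-d}$. Since $\int\max(\eta,|y-x_i|)^{-d}\,dm(y)\le CJ$, we obtain
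$$\mathbb E(\delta_{k+1}^{-d}\mid\mathcal F_k)\le CJ^2\varepsilon^{-d}\delta_k^{-d}\qquad(k<J).$$
This also holds trivially when $\delta_k\le6\eta$. Thus $\mathbb E\delta_k^{-d}\le J^{Ck}$, and Markov's inequality finishes the proof. ∎

We use the following consequence of the matrix Efron–Stein inequality [PMT, Theorem 4.2]. Let $Q$ be a bounded Hermitian $D\times D$ matrix depending on finitely many independent parameters. Suppose that $\sum_z(Q-Q_z)^2\preceq sI$ whenever each $Q_z$ is obtained from $Q$ by changing only the parameter $z$. Then, for every integer $p\ge1$,
$$\mathbb P(\|Q-\mathbb EQ\|\ge1)\le D(2ps)^p.\tag{4.4}$$

Put $R=2^K$ and $T=(R/\varepsilon)^2=e^{O(K)}$.

**Lemma 4.3 (one scale).** *Let $G$ be as in (3.1), with $\ell=\ell_j$ and $K^4\le j\le J$. Assume $m(Z_{K^2}(F,\ell))\le\ell^dJ^{CK^2}$. With probability at least $1-J^{-2}$,*
$$\omega_{R\ell}(u)\le J\big(\omega_\ell(u)+T\|u\circ G-\zeta u\|\big)\tag{4.5}$$
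*for all $u\in L^2_0$ and all $\zeta$ with $\zeta^{2^J}=1$.*

*Proof.* Fix $\zeta$. On $L^2_0$ define the deterministic Hilbert norm
$$[u]^2=\omega_\ell(u)^2+\|u\circ F-\zeta u\|^2.$$
By (3.4), $\|u\circ G-\zeta u\|\le C[u]$ for every realization. Hence $\|Su-u\|^2\le\mathcal E_1(u)\le C[u]^2$.

Let $\mathcal H$ be the span of the eigenfunctions with $0<\lambda_i\le\ell^{-2}$, equipped with $[\cdot]$. Weyl's bound gives $\dim\mathcal H\le C\ell^{-d}$.

*Step 1: smoothing.* For $u\in\mathcal H$, put $v=S^{K^3}u$. Since $S$ is an $L^2$ contraction and $[\cdot]\le C\|\cdot\|$,
$$\|v-u\|\le CK^3[u],\qquad[v]\le CK^3[u].\tag{4.6}$$
Let $q=2d/(d-2)$. Sobolev's inequality gives $\|u\|_{L^q}\le C\|\nabla u\|\le C\ell^{-1}[u]$. Jensen's inequality gives $\|v\|_\infty\le\|p_{K^3}\|_\infty^{1/q}\|u\|_{L^q}$. Since $j\ge K^4$, (3.2) applies, and therefore
$$\|v\|_\infty^2\le\beta\ell^{-d}[u]^2,\qquad\beta=e^{-cK^3}.\tag{4.7}$$

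For $1\le t\le T$, consider the random Hermitian form on $\mathcal H$
$$Q^t(u)=\|v\circ G^t-\zeta^tv\|^2.$$

*Step 2: its expectation.* We claim that
$$\mathcal E_t(v)\le\mathbb EQ^t(u)+[u]^2.\tag{4.8}$$
By the exploration principle, it suffices to bound the contribution to $\mathcal E_t(v)$ of paths having a *return*, that is, $|X_i-X_k|\le10\ell$ for some $i<k<t$.

By (3.3) and stationarity, paths with a return of length $k-i\le K^2$ contribute at most
$$4T\,m(Z_{K^2}(F,\ell))\|v\|_\infty^2\le4TJ^{CK^2}\beta[u]^2=o(1)[u]^2.$$

For longer returns, use
$$|v(X_t)-\zeta^tv(X_0)|^2\le T\sum_{s<t}|v(X_{s+1})-\zeta v(X_s)|^2.\tag{4.9}$$
Fix $s$ and $i<k$ with $k-i>K^2$. At least one of $k-\max(i,s+1)$ and $\min(k,s)-i$ is at least $n_0=\lfloor K^2/2\rfloor$. Apply the Markov property forwards in the first case and backwards in the second. In both cases,
$$\mathbb P\big(|X_i-X_k|\le10\ell\mid X_s,X_{s+1}\big)\le C\ell^d\|p_{n_0}\|_\infty.$$
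By (3.2) and (4.6), the longer returns contribute at most
$$CT^4\varepsilon^{-d}e^{-a_0n_0}\mathcal E_1(v)=o(1)[u]^2.$$
This proves (4.8).

*Step 3: concentration.* Write $Q=Q^t$, and identify forms with operators on $\mathcal H$. Let $G_z,Q_z$ result from changing only $\xi_z$. Set
$$U_z=B(z,5\ell),\qquad B_z=\bigcup_{0\le i<t}G^{-i}U_z,\qquad V_z=\bigcup_{|i|\le T}G^iU_z.$$
We have $G_z=G$ outside $U_z$, and hence $G_zU_z=GU_z$. It follows that $G_z^t=G^t$ outside $B_z$, and that $G^iB_z$ and $G_z^iB_z$ lie in $V_z$ for $0\le i\le t$. Each point belongs to at most $CT$ of the sets $V_z$.

Write $Q-Q_z=A_z-A_z'$, where
$$A_z(u)=\int_{B_z}|v\circ G^t-\zeta^tv|^2dm,\qquad A'_z(u)=\int_{B_z}|v\circ G_z^t-\zeta^tv|^2dm.$$
These forms are nonnegative. They have norm at most $CT\beta$, by (4.7) and $m(B_z)\le CT\ell^d$. Telescoping as in (4.9) and using invariance of $m$, we get
$$A_z(u)+A_z'(u)\le T^2\int_{V_z}\big(|v\circ G-\zeta v|^2+|v\circ G_z-\zeta v|^2\big)dm.$$
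Summing over $z$ gives
$$\sum_z(A_z+A'_z)(u)\le CT^3\|v\circ G-\zeta v\|^2+2T^2\sum_z\|v\circ G_z-v\circ G\|^2.$$

For a function $w$, the quantity $\|w\circ G_z-w\circ G\|^2$ is at most $4\int_{GU_z}|w|^2$. If $w$ is $C^1$, it is also at most $C\ell^2\int_{GU_z}|\nabla w|^2$. The sets $GU_z$ have bounded overlap, so the last sum is at most $C\omega_\ell(v)^2$. By (4.6),
$$\sum_z(Q-Q_z)^2\preceq2\sum_z\big(A_z^2+(A_z')^2\big)\preceq CT\beta\sum_z(A_z+A_z')\preceq CT^4K^6\beta\,I.$$
The last constant is at most $e^{-cK^3}$.

Apply (4.4) with $p=J$, and take a union bound over the $T$ values of $t$ and the $2^J$ values of $\zeta$. Together with (4.8), this shows that, with probability at least $1-J^{-2}$,
$$\mathcal E_t(v)\le Q^t(u)+2[u]^2\qquad\text{for all }u\in\mathcal H,\ t\le T\text{ and }\zeta.\tag{4.10}$$

*Step 4: gaining a scale.* Put $\Theta=\max_{t\le T}\mathcal E_t(v)$ and $w=\frac1T\sum_{t=0}^{T-1}S^tv$. Then $\|w-v\|\le\sqrt\Theta$, and
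$$\mathcal E_1(w)=\frac2T\operatorname{Re}\langle v-S^Tv,\,v+(w-v)\rangle\le\frac{3\Theta}T.$$
Since $R\ell=\sqrt T\,\sigma$, (3.4) gives $\omega_{R\ell}(w)\le\sqrt T\,\omega_\sigma(w)\le C\sqrt\Theta$. By (4.6) and (4.10),
$$\omega_{R\ell}(u)\le CK^3[u]+C\max_{t\le T}\|u\circ G^t-\zeta^tu\|\qquad(u\in\mathcal H).$$

Every $u\in L^2_0$ is within $\sqrt2\,\omega_\ell(u)$, in $L^2$, of its spectral projection to $\mathcal H$. The three seminorms in the last inequality are bounded by $C\|\cdot\|$. The inequality therefore extends to $L^2_0$, with a larger $C$.

Finally, $[u]\le C(\omega_\ell(u)+\|u\circ G-\zeta u\|)$ by (3.4), and the maximum is at most $T\|u\circ G-\zeta u\|$. This proves (4.5). ∎

*Proof of Proposition 4.1.* We have $|g^kx-(F^{(j)})^kx|\le\Lambda^k\ell_j$. Lemma 4.2, Fubini's theorem and Markov's inequality show that, with probability tending to one,
$$m(Z_{K^2}(F^{(j)},\ell_j))\le\ell_j^dJ^{CK^2}\ \text{ for all }j,\qquad m(Z_{t_1}(g,\eta))\le\eta^dJ^{Ct_1}.$$
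The condition on $F^{(j)}$ does not involve the $j$th layer. Apply Lemma 4.3 conditionally on the other layers, and take a union bound over $j$. We obtain a realization $g$ satisfying (4.1), and satisfying (4.5) with $G=g$ for all $K^4\le j\le J$.

Iterate (4.5) over $j=J,J-K,\dots,K^4+K$, and then use $\|u\|\le C2^{K^4}\omega_{\ell_{K^4}}(u)$. There are fewer than $K^4$ steps, so
$$\|u\|\le e^{O(K^4\log K)}\big(\omega_\eta(u)+\|u\circ g-\zeta u\|\big)\qquad(u\in L^2_0).$$
The constant is $o(2^J)$. After doubling it, the inequality holds for every $\zeta$ of modulus one.

Now fix $g$ and consider $G=g\circ h$ with a new layer of scale $\eta$. By (3.4), the parenthesis above is at most $C\varepsilon^{-1}\mathcal E_1(u)^{1/2}$. Thus, for some $\gamma\ge e^{-O(K^4\log K)}$, we have $\mathcal E_1(u)\ge2\gamma\|u\|^2$ for all $\zeta$. Equivalently,
$$|\langle Pu,u\rangle|\le(1-\gamma)\|u\|^2\qquad(u\in L^2_0).$$
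Berger's power inequality [Pea] says that an operator of numerical radius at most $\nu$ has $t$th power of norm at most $2\nu^t$. Hence $\|P^t|_{L^2_0}\|\le2(1-\gamma)^t$. Also $\sup|Pu|\le C(\varepsilon\eta)^{-d/2}\|u\|$, by (N2). So (4.2) holds with $\tau=\lceil J^2/\gamma\rceil$. ∎

## 5. Proof of Theorem 2.1

Fix $g$ from Proposition 4.1 and let $G=g\circ h$, with $h$ a layer of scale $\eta$. We show that some realization of $G$ belongs to $\mathcal G$. Set
$$L=J\tau,\qquad n=L^2,\qquad s=20\Lambda^{2t_1}\eta,\qquad r=C_1L^4s,$$
where $C_1$ is a large constant. Let $t_2$ be the largest integer with $\Lambda^{t_2}\le\eta^{-1/10}$. Then
$$\log L=o(t_1),\qquad t_1=o(J),\qquad t_2\ge cJ,\qquad r=\eta e^{o(J)}.$$

Choose smaller $\mathcal V'\ni m$ and $O'\neq\emptyset$, and $\kappa>0$, such that every sequence uniformly $\kappa$-close to a $(\mathcal V',O')$-typical sequence is $(\mathcal V,O)$-typical.

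For a bounded mean-zero function $\psi$, (4.2) gives
$$\mathbb E_x\Big|\frac1L\sum_{t=1}^L\psi(X_t)\Big|^2\le\frac3J\|\psi\|_\infty^2.$$
Also $\mathbb P_x(X_L\in O')\ge m(O')-1/J$. Hence, uniformly in $x$,
$$\mathbb P_x\big((X_1,\dots,X_L)\text{ is }(\mathcal V',O')\text{-typical}\big)\ge m(O')-o(1).\tag{5.1}$$

### A finite description of the discs

Consider the flat discs $\exp_y\{v\in V:|v|\le r_1\}$, where $V\subset T_yM$ has dimension $\dim E$. They form a compact, smooth, finite-dimensional family. Fix $e^{O(n)}$ finite subsets of $M$ such that every flat disc is within Hausdorff distance $\Lambda^{-2n}$ of one of them.

A *datum* consists of one of these finite sets $\Delta$ and points $b_{-n},\dots,b_0\in\mathcal N_\eta$. Writing $b_t=g^tb_0$ for $t>0$, we require
$$|b_t-b_{t'}|>\sqrt\eta\qquad\text{whenever }0\le t\le t_2,\ -n\le t'<t.\tag{5.2}$$
There are at most $e^{O(nJ)}\le e^{O(L^3)}$ data. Each datum defines a random finite set
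$$Y=\{G^nw:\ w\in\Delta,\ |G^{n+t}w-b_t|\le r\text{ for }-n\le t\le0\}.$$
Call the datum *rich* if $Y$ contains $L^4$ points at mutual distances at least $s$.

**Lemma 5.1.** *With probability tending to one, for every rich datum some $y\in Y$ has $(Gy,\dots,G^Ly)$ $(\mathcal V',O')$-typical.*

*Proof.* Fix a datum. First reveal all parameters within $r+5\eta$ of $b_{-n},\dots,b_{-1}$. These determine $Y$. If the datum is rich, select $L^4$ separated points of $Y$ by a fixed rule. Put
$$\Omega=Z_{t_1}(g,\eta)\cup\bigcup_{-n\le t<t_1}B(b_t,3\Lambda^{t_1}r).$$
By (4.1), $m(\Omega)\le\eta^de^{o(J)}$.

Explore the orbits of the selected points one after another. At time $0\le t<L$, abandon the current orbit if its current point $x_t$ satisfies either of these conditions:

1. $t>t_2$ and $x_t\in\Omega$;
2. $x_t$ is within $10\eta$ of a previously used point, on this or an earlier orbit.

Otherwise *use* $x_t$: reveal the parameters within $5\eta$ of it and compute $x_{t+1}$.

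For $t\le t_2$ we have
$$|x_t-b_t|\le\Lambda^t(r+\eta)=o(\sqrt\eta).\tag{5.3}$$
The parameters needed at a used point were not revealed initially. This follows from (5.2) and (5.3) if $t\le t_2$, and from rule 1 otherwise. By rule 2, they were not revealed later either. Conditionally on the earlier explorations, the current orbit therefore has the law of the chain stopped by these rules.

We bound the conditional probability of abandonment. By (3.2), rule 1 applies with probability at most
$$L\,m(\Omega)\|p_{t_2}\|_\infty=o(1).$$
Rule 2 may be triggered by an earlier orbit at a time $t\ge t_1$, or by a point of the same orbit at least $t_1$ steps earlier. There are at most $L^5$ used points, so these events have total probability at most
$$CL^6\eta^d\|p_{t_1}\|_\infty=o(1).$$

There is no other way to be abandoned:

- A return to the same orbit after fewer than $t_1$ steps is impossible for $t\le t_2$, by (5.2) and (5.3). For $t>t_2$ it falls under rule 1, by (3.3).
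- Suppose $t<t_1$, and let $x'_{t'}$ be a used point of an earlier orbit. If $t'>t_2$, then $x'_{t'}\notin\Omega$, whereas $\Omega$ contains every point within $10\eta$ of $x_t$. If $t'\le t_2$ and $t'\ne t$, then (5.2) and (5.3) keep the points apart. If $t'=t$, their distance is at least $\Lambda^{-t}s-2\Lambda^t\eta>10\eta$.

By (5.1), each exploration thus produces a complete typical orbit with conditional probability at least $m(O')/2$. All $L^4$ explorations fail with probability at most $e^{-cL^4}$. A union bound over the $e^{O(L^3)}$ data finishes the proof. ∎

**Lemma 5.2.** *For every realization of $G$ and every $\infty$-hyperbolic point $x$ of $G$, there is a rich datum such that all points of $Y$ lie within $C\theta^n+\Lambda^{-n}$ of $W^G_\rho(x)$.*

*Proof.* Let $\Gamma$ be the image at $x$ of the flat graph $E_G(G^{-n}x)$. By (D1), $\Gamma[\rho]$ lies within $C\theta^n$ of $W^G_\rho(x)$.

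We first choose a point of $\Gamma[\rho/2]$ without close returns. By (D2), there is a constant $k_0$ such that $G^{-k}$ is $\frac12$-Lipschitz on $\Gamma[\rho]$ for $k_0\le k\le n$. This remains true for $n<k\le n+t_2$, because $C_0e^{-an/2}\Lambda^{t_2}\to0$. For each of these $k$, the set
$$\{y\in\Gamma[\rho/2]:|G^{-k}y-y|\le\eta^{1/3}\}$$
has diameter at most $4\eta^{1/3}$. There are only $e^{o(J)}$ such sets, so some $x'\in\Gamma[\rho/2]$ lies outside all of them.

For $1\le k<k_0$ we have $|G^{-kk_0}x'-x'|\le C|G^{-k}x'-x'|$. Hence $|G^{-k}x'-x'|\ge c\eta^{1/3}$ for all $1\le k\le n+t_2$. For $t,t'$ as in (5.2), it follows that
$$|G^tx'-G^{t'}x'|\ge c\Lambda^{-t_2}\eta^{1/3}\ge c\eta^{13/30}.$$
Choose $b_t\in\mathcal N_\eta$ within $\eta$ of $G^tx'$ for $-n\le t\le0$. For $0<t\le t_2$ we then have $|b_t-G^tx'|\le2\Lambda^t\eta\le2\eta^{9/10}$. So (5.2) holds. Choose $\Delta$ approximating the flat disc $D$ tangent to $E_G$ at $G^{-n}x$.

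The disc $\Gamma[\rho]$ contains $L^4$ points that are $2s$-separated and lie within $CL^4s$ of $x'$. By (D2), their $n$th preimages lie in $D$, and their first $n$ backward iterates stay within $r/2$ of those of $x'$, provided $C_1$ is large. Approximating these preimages by points of $\Delta$ changes the next $n$ iterates by at most $\Lambda^{-n}=o(\eta)$. Thus the datum is rich.

Conversely, let $G^nw\in Y$, and take $w'\in D$ within $\Lambda^{-2n}$ of $w$. For $0\le i\le n$, the point $G^iw'$ is within $2r$ of $G^{i-n}x'$. By (D2), it is therefore within $r_1$ of $G^{i-n}x$. So this orbit is computed by the maps $\hat G$, and $G^nw'$ is the exponential of a point of $\Gamma$. Being within $2r$ of $x'$, it lies in $\Gamma[\rho]$. Finally, $|G^nw-G^nw'|\le\Lambda^{-n}$. ∎

Take a realization $G$ satisfying the conclusion of Lemma 5.1. Since $n=L^2$, we have $\Lambda^L(C\theta^n+\Lambda^{-n})<\kappa$ for large $K$. Lemma 5.2 then shows that $W^G_\rho(x)$ contains a point with a $(\mathcal V,O)$-typical orbit of length $L$, for every $\infty$-hyperbolic $x$. Thus $G\in\mathcal G$ for large $K$, and $G\to f$. This proves Theorem 2.1. ∎

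## 6. Proofs of the main theorems

### Proof of Theorem A

Suppose $E$ is uniformly expanded. Choose $N$ and $a$ with $\varphi\le-a$. Then every point is $\infty$-hyperbolic, and $W^g_\rho(x)$ is a local strong unstable manifold.

Apply Theorem 2.1 to a nonempty open set $O$. If $g\in\mathcal G$ and $x\in M$, then $g^L(W^g_\rho(g^{-L}x))$ meets $O$. So every leaf meets $O$. Letting $O$ run through a countable basis shows that the foliation is minimal for generic $g\in\mathcal U_m$.

For each value of $\dim E$, countably many such neighborhoods cover the open set of maps having such a bundle. This proves the first assertion. The second follows from the first and [NR1, Theorem A], stated in Section 1. ∎

### Reaching a periodic point

We use two known results. Write $W^\pm(x)$ for the set of $y$ with $\limsup_{k\to\infty}\frac1k\log|g^{\mp k}x-g^{\mp k}y|<0$, where $g$ is the map under consideration.

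**(E1)** ([ACW1, Theorem B and Corollary 2] and [AB]; see [NR1, Theorem 3.1].) A generic $f_0\in\mathcal D$ is weakly mixing. It has a dominated splitting $E^+\oplus E^-$, with almost everywhere positive exponents on $E^+$ and negative exponents on $E^-$. It has a hyperbolic periodic point $q$ of unstable index $\dim E^+$ such that, for almost every $x$, $W^+(x)$ meets the stable manifold of the orbit of $q$ and $W^-(x)$ meets its unstable manifold.

**(E2)** ([HHTU, Theorem A].) Let $g$ be a conservative $C^{1+\alpha}$ diffeomorphism with a hyperbolic periodic point $q$. Let $H^+$ be the set of regular points $x$ for which $W^+(x)$ transversely meets the stable manifold of the orbit of $q$, and define $H^-$ symmetrically. If both sets have positive measure, they coincide modulo null sets and form a hyperbolic ergodic component.

Fix $f_0$ as in (E1), and put $\varphi^\pm=\frac1N\log\|Df_0^{\mp N}|_{E^\pm}\|$. By (E1) and domination, we can choose $N$ large and $a>0$ small so that
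$$\int\varphi^\pm\,dm<-2a,\qquad\varphi^+\circ g^N+\varphi^-<-4a\quad\text{for all }g\text{ near }f_0.\tag{6.1}$$
Use Section 2 with $E=E^+$ and $\varphi=\varphi^+$. Let $q_g$ denote the continuation of $q$.

**Lemma 6.1.** *There are open neighborhoods $\mathcal U'\subset\mathcal U$ of $f_0$ and $\mathcal V$ of $m$ with the following property. For each $0<\rho'\le\rho_0$ there is $L_0$ such that, if $g\in\mathcal U'$, $L\ge L_0$ and $\frac1L\sum_{t=1}^L\delta_{g^ty}\in\mathcal V$, then every disc of radius $\rho'$ centered at $y$ meets $W^s(g^iq_g)$ for every $i$.*

*Proof.* By Pliss's lemma there is $\vartheta>0$ such that, whenever $\frac1L\sum_{t=1}^L\varphi(g^ty)<-2a$, the point $g^ty$ is $t$-hyperbolic for at least $\vartheta L$ values $1\le t\le L$.

For $f_0$, the sets $\{x:W^+(x)\cap W^s(f_0^iq)\ne\emptyset\}$ are cyclically permuted and cover almost all of $M$. By weak mixing, each has full measure. For almost every $x$, each $y\in W^+(x)$ satisfies $f_0^{-k}y\in W^{f_0}_{\rho_0/2}(f_0^{-k}x)$ for all large $k$. This is the unstable manifold theorem for dominated hyperbolic measures [ABC, §8].

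Thus almost every backward orbit eventually stays in the set of points $x$ for which $W^{f_0}_{\rho_0/2}(x)$ meets every $W^s(f_0^iq)$. This set has full measure, by Poincaré recurrence.

These intersections are transverse, since the stable manifolds are tangent to $E^-$. They therefore persist under $C^0$-small perturbations of the disc and $C^1$-small perturbations of the map. Taking a compact subset of large measure, we find an open set $O_1$ with $m(O_1)>1-\vartheta/2$, a neighborhood $\mathcal U'$ and $\kappa'>0$ with the following property. If $g\in\mathcal U'$, $x\in O_1$ and $\Gamma$ is a graph $\kappa'$-close to $\Gamma_g(x)$, then $\Gamma[\rho_0]$ meets every $W^s(g^iq_g)$.

Let $\mathcal V=\{\mu:\int\varphi\,d\mu<-2a,\ \mu(O_1)>1-\vartheta/2\}$. For $y$ as in the statement, there is $t\ge\vartheta L/2$ such that $g^ty$ is $t$-hyperbolic and lies in $O_1$. If $L_0$ is large, (D1) and (D2) show that the $t$th image of the given disc contains a disc $\Gamma[\rho_0]$ as above. Pull the intersections back by $g^t$. ∎

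### Proof of Theorem B

Take $\mathcal V$ and $L_0$ from Lemma 6.1 with $\rho'=c_0\rho_0$. Apply Theorem 2.1 with $\rho=\rho_0/2$ and $O=M$. By (D3), all $g$ in an open dense subset of $\mathcal U'\cap\mathcal U_m$ have the following property:

> $(*)$ For every $\infty$-hyperbolic point $x$, the disc $W^g_{\rho_0}(x)$ meets every $W^s(g^iq_g)$.

These intersections are transverse, and the disc lies in $W^+(x)$ by (D2). Apply the same argument to $f_0^{-1}$, $E^-$ and $\varphi^-$. We obtain an open dense subset of a conservative neighborhood of $f_0$ on which (6.1), $(*)$ and its analogue for the inverse all hold.

Let $g$ be a $C^{1+\alpha}$ map in this set, and let $\bar\varphi^\pm$ be the Birkhoff averages of $\varphi^\pm$. By (6.1), the sets $A^\pm=\{\bar\varphi^\pm<-2a\}$ both have positive measure, and their union has full measure.

For almost every $x\in A^+$, the sums $\sum_{i<k}(\varphi^+(g^{-i}x)+a)$ tend to $-\infty$. If $k\ge0$ maximizes this sum, then $g^{-k}x$ is $\infty$-hyperbolic. By $(*)$, $W^+(x)$ meets $W^s(q_g)$ transversely. Symmetrically, $W^-(x)$ meets $W^u(q_g)$ transversely for almost every $x\in A^-$.

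Now (E2), applied to each positive power of $g$, shows that all these powers are ergodic and that $m$ is hyperbolic. By Pesin's theorem [Pe], an ergodic hyperbolic volume is Bernoulli up to a finite cyclic factor. Ergodicity of all powers makes this factor trivial.

The maps $f_0$ satisfying (E1) are dense in $\mathcal D$. The union of the open sets just constructed is therefore dense in $\mathcal D$. ∎

### Proof of Theorem C

Let $f_0$ be partially hyperbolic and satisfy (E1). Take $\mathcal U'$ and $\mathcal V$ from Lemma 6.1. The set $\mathcal V$ contains a ball of some radius $2\kappa$ around $m$ in the $1$-Wasserstein metric. Apply Theorem 2.1 to the uniformly expanded bundle $E^u$, with the ball of radius $\kappa$, with $O=M$, and with $\rho$ small compared with $\kappa$. In this proof, $W^g_\rho$ denotes local strong unstable manifolds.

Let $g\in\mathcal G\cap\mathcal U'$, not necessarily conservative, and let $x\in M$. Choose successively points $y_0\in W^g_\rho(x)$ and $y_{k+1}\in W^g_\rho(g^Ly_k)$ with typical orbits of length $L$. By (D2), the points $g^{-kL}y_k$ converge to a point $y$ satisfying
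$$|g^{kL+t}y-g^ty_k|\le C\rho\quad(0\le t\le L),\qquad|g^{-i}y-g^{-i}x|\le Ce^{-ci}\quad(i\ge0).$$
The empirical measures of $y$ at the times $kL$ therefore lie in $\mathcal V$.

Lemma 6.1, applied with arbitrarily small $\rho'$, shows that $y$ lies in the closure of every $W^s(g^iq_g)$. Hence $g^{-i}x$ is within $Ce^{-ci}$ of $\overline{W^s(q_g)}$. Since $x$ and $i$ are arbitrary, $W^s(q_g)$ is dense.

The same argument for the inverse gives density of $W^u(q_g)$. Both conclusions hold on an open subset of $\mathrm{Diff}^1(M)$ whose conservative part is dense in a neighborhood of $f_0$ in $\mathrm{Diff}^1_m(M)$. By the inclination lemma, they imply topological mixing. Taking the union over $f_0$ finishes the proof. ∎
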